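\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{{\bf Remark}}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\bx}{\mathbf x}
\newcommand{\sP}{\mathsf P}
\newcommand{\cT}{\mathcal T}
\newcommand{\ii}{\mathrm i}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\lmax}{\lambda_{\max}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Tracy-Widom law for exchangeable random matrices]{Tracy-Widom law for the extreme eigenvalues of exchangeable random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
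\subjclass[2020]{60B20, 60G09, 62H15}
\keywords{extreme eigenvalues, exchangeable arrays, sample correlation matrices, rank correlation, Tracy-Widom law}

\begin{abstract}
Let $H=(h(\bx_i,\bx_j,U_{ij}))$ be a symmetric $p\times p$ matrix, where the $\bx_i$ are i.i.d.\ in an arbitrary space, the $U_{ij}$ are independent noise variables and $h$ is an arbitrary kernel. Every matrix of pairwise association statistics of i.i.d.\ variables has this form. We assume that the off-diagonal entries of $H$ and $H^2$ have size $p^{-1/2}$ and that the spectral edge is regular. No Gram structure, smoothness or concentration inequality is assumed. We prove that the largest eigenvalue is the sum of a constant, an explicit linear statistic of the $\bx_i$, and a Tracy-Widom ($TW_1$) variable on the scale $p^{-2/3}$. This identifies all limit laws and gives a necessary and sufficient condition for $TW_1$. As an application, we obtain $TW_1$ for both extreme eigenvalues of the matrix built from any rank correlation coefficient that is stable under transpositions.
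\end{abstract}

\maketitle

\section{Introduction}

Consider $p$ variables, each observed $n$ times, with $p$ large. A standard test of their independence computes a measure of association for every pair, arranges the results in a $p\times p$ matrix, and rejects when the largest eigenvalue is too big. For Pearson's coefficient and independent light-tailed observations, Bao, Pan and Zhou \cite{BPZ} and Pillai and Yin \cite{PY} showed that the null distribution is asymptotically the Tracy-Widom law $TW_1$. One would like to know the null distribution whichever coefficient is used, and whatever the law of a single variable may be. If the variables are i.i.d., all such matrices have the form
\begin{equation}\label{model}
H_{ij}=h(\bx_i,\bx_j,U_{ij})\quad(i\ne j),\qquad H_{ii}=h_0(\bx_i),\qquad 1\le i,j\le p .
\end{equation}
Here the $\bx_i$ are i.i.d.\ with law $\mu$ on a standard Borel space, the $U_{ij}=U_{ji}$ are independent uniform variables, and the real function $h$ is symmetric in its first two arguments. Everything may depend on $p$. By the Aldous-Hoover theorem \cite{Ald}, \eqref{model} is the general corner of an infinite jointly exchangeable symmetric array whose disjoint principal blocks are independent. Wigner, Gram and kernel matrices are examples. This paper determines the fluctuations of $\lmax(H)$. The smallest eigenvalue is treated by passing to $-H$.

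Write $\av{\phi}=\int\phi\,d\mu$. We identify kernels with integral operators on $L^2(\mu)$ and functions with multiplication operators. Let
\[
T(x,x')=\E h(x,x',U),\qquad \nu(x,x')=p\Var h(x,x',U),\qquad S=pT,\qquad T_x=T(x,\cdot).
\]
For a bounded function $w$ such that $1-wS$ is invertible, put
\[
\Gamma_w=T(1-wS)^{-1},\qquad
a_w(x)=h_0(x)+p\av{T_x\,(1-wS)^{-1}wT_x}+\av{\nu(x,\cdot)w}.
\]
The diagonal entries of $(E-H)^{-1}$ will be approximated by $q(\bx_i)$, where $q$ solves the Dyson equation $1/q=E-a_q$. We work under two conditions, in which the positive constants $c,C,C_m$ do not depend on $p$.

\medskip\noindent
{\bf Condition $\mathbf C_1$} (mean field). We have $|h_0|\le C$, $\|S\|\le C$ and $p\,\E[H_{12}^2|\bx_1]\le C$. For every $m$,
\[
\E|p^{1/2}H_{12}|^m+\E|p^{3/2}\av{T_{\bx_1}T_{\bx_2}}|^m\le C_m .
\]

\noindent
{\bf Condition $\mathbf C_2$} (regular edge). There are a number $E_+$ and functions $q_*,f$ with values in $[c,C]$ such that $\av{f^2}=1$,
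\[
q_*^{1/2}Sq_*^{1/2}\le 1-c,\qquad 1/q_*=E_+-a_{q_*},
\]
and the kernel $F(x,x')=q_*(x)\big(p\Gamma_{q_*}(x,x')^2+\nu(x,x')\big)q_*(x')$ satisfies
\[
Ff=f,\qquad \|(1-F+f\otimes f)^{-1}\|_{L^\infty\to L^\infty}\le C .
\]

\begin{remark}
The quantity $p\av{T_{\bx_1}T_{\bx_2}}$ is essentially $\E[(H^2)_{12}|\bx_1,\bx_2]$. For Pearson's matrix the $\bx_i$ are unit vectors and $H_{ij}=\bx_i\cdot\bx_j$. Then $\mathbf C_1$ holds as soon as $\|\E\bx_1\bx_1^T\|\le C/p$ and $p^{1/2}\bx_1\cdot\bx_2$ has bounded moments, by the argument for \eqref{major}. The observations of one variable may otherwise depend on each other in any way.
\end{remark}

\begin{remark}
The operator $F$ is the analogue of the saturated self-energy operator of \cite{AEK}. The equation $Ff=f$ says that the real solution of the Dyson equation ends at $E_+$. The last bound in $\mathbf C_2$ holds if $F$ has a spectral gap below $1$ and its rows are bounded in $L^2$. Some irreducibility of this kind is needed, since \eqref{model} includes block diagonal matrices.
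\end{remark}

Earlier results on edge fluctuations use more structure than \eqref{model}. Bao treated Spearman's and Kendall's coefficients \cite{BaoS,BaoK} through their Gram representations. Correlated entries with decaying correlations are treated in \cite{AEKS}. For Gram matrices, the most general result we know is that of Chen and Lyu \cite{CL}, which builds on \cite{FMPW,MM}. It requires a dimension comparable to $p$ and optimal concentration of all quadratic forms of $\bx_1$. Heavy-tailed Pearson matrices, which are outside $\mathbf C_1$, are studied in \cite{LPZZ,LLLXZ}. Cheng and Singer \cite{CS} asked for the limit law of the largest eigenvalue of inner-product kernel matrices, and for extensions to general kernels. For inner-product kernels, global laws and first order limits of the extreme eigenvalues are in \cite{CS,LuY,KNH}. Global laws for Chatterjee's, Hoeffding's and related rank coefficients are in \cite{DHY1,DHY2}.

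To state the first of our two main theorems, define
\[
g=q_*f,\qquad \gamma=\av{f^3}+p^2\tr(g\Gamma_{q_*})^3,\qquad \varsigma=\frac{\gamma^{1/3}}{\av g},\qquad
y_k=\frac1p\sum_{i\le k}\big(f(\bx_i)-\av f\big).
\]

\begin{theorem}\label{main}
Under $\mathbf C_1$ and $\mathbf C_2$, the number $\gamma$ is bounded above and below by positive constants, and as $p\to\infty$,
\begin{equation}\label{maineq}
\frac{p^{2/3}}{\varsigma}\Big(\lmax(H)-E_+-\frac{y_p}{\av g}\Big)\stackrel d\longrightarrow TW_1 .
\end{equation}
Let $\alpha_p=p^{1/3}\gamma^{-2/3}\Var f(\bx_1)$ and $\Xi_p=p^{2/3}(\lmax(H)-E_+)/\varsigma$.
\begin{enumerate}
\item[(i)] If $\alpha_p\to\alpha<\infty$, then $\Xi_p$ converges in law to the convolution of $TW_1$ and $N(0,\alpha)$.
\item[(ii)] If $\alpha_p\to\infty$, then $\Xi_p/\sqrt{\alpha_p}$ converges in law to $N(0,1)$.
\end{enumerate}
In particular, $\Xi_p\stackrel d\to TW_1$ if and only if $\Var f(\bx_1)=o(p^{-1/3})$.
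\end{theorem}

For $T=0$ and $\nu=1$ one has $f=q_*$, and this is the transition known for Wigner matrices with an i.i.d.\ diagonal deformation \cite{Joh,LS}.

For rank statistics both conditions can be checked once and for all. If the variables are independent and each has exchangeable observations without ties, their rank vectors $\bx_1,\dots,\bx_p$ are independent uniform elements of the symmetric group $\mathfrak S_n$. Call $\rho:\mathfrak S_n\to\mathbb R$ a \emph{stable rank coefficient} if $\rho(\pi)=\rho(\pi^{-1})$ and, for uniform $\pi$, every $m$ and every transposition $\tau$,
\[
\E\rho=\E[\rho\operatorname{sgn}]=0,\qquad \E\rho^2=1,\qquad \E|\rho|^m\le C_m,\qquad
\E(\rho(\pi\tau)-\rho(\pi))^2\le C/n .
\]

\begin{theorem}\label{rank}
Let $\rho$ be a stable rank coefficient, $H_{ij}=p^{-1/2}\rho(\bx_i\bx_j^{-1})$ for $i\neq j$, and $H_{ii}=0$. Suppose that $p\le Cn$ and that the eigenvalues $\sigma_a$ of $S$ are at least $-1+c$. Then
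\[
\varphi(x)=\frac1x+\frac1p\sum_a\frac{\sigma_a^2x}{1-\sigma_ax}
\]
has a unique critical point $x_*>0$ with $\sigma_ax_*<1$ for all $a$, and
\[
p^{2/3}\,\frac{\lmax(H)-\varphi(x_*)}{(\varphi''(x_*)/2)^{1/3}}\stackrel d\longrightarrow TW_1 .
\]
If $\limsup p/n<1$, the assumption on the $\sigma_a$ always holds, so the conclusion applies to both $H$ and $-H$.
\end{theorem}

\begin{remark}
A symmetric coefficient is stable after standardization if its variance is of order $1/n$, it changes by $O(1/n)$ under a transposition, and it is a sum of terms that each involve boundedly many values of $\pi$ or of $\pi^{-1}$. This covers Spearman's rho and footrule, the coefficients of Kendall, Gini and Blomqvist, and the symmetrized coefficient of Chatterjee.
\end{remark}

\noindent
{\bf Definition 1.} An event holds with \emph{overwhelming probability} if it fails with probability $O(p^{-D})$ for every $D$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\epsilon>0$ we have $|X|\le p^\epsilon Y$ with overwhelming probability, uniformly in all parameters. We write $X\lesssim Y$ for $|X|\le CY$, and $X\asymp Y$ for $cY\le X\le CY$.

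\medskip
The proof starts from the fact that $\lmax(H)<E$ exactly when Gaussian elimination of $E-H$ meets only positive pivots. We eliminate the rows in random order and replace those not yet reached by an effective medium, as in the coherent potential approximation \cite{Sov}. The Schur complement is then almost a martingale. This is a form of the method of characteristics \cite{vSW,AH}. The quadratic variation involves fourth moments, about which our conditions say nothing. The key observation is that the entrywise square of the Schur complement solves a matrix Riccati equation, up to an error that is small in operator norm. (Equations for squared resolvent entries are also central for band matrices \cite{YY}.) This gives a local law, and then the Gaussian rule for fourth moments. Finally, a Green function comparison in the spirit of \cite{EYY,PY} trades the last $p^{2/3+\epsilon}$ rows for a small GOE component, to which the theorem of Landon and Yau \cite{LY} applies.

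Section 2 collects the tools. Section 3 proves the local law, rigidity and the moment rule. Section 4 contains the comparison theorem, and Section 5 proves Theorems \ref{main} and \ref{rank}. Two preparatory lemmas are proved in the appendices.

\section{Basic Tools}

We begin with a deformation of the Dyson equation. For parameters $\sP=(s,t,w,E)$ with $w\in L^\infty$, close to $\sP_*=(1,0,0,E_+)$, consider
\begin{equation}\label{dyson}
1/q=E-a_\omega-t\av\omega,\qquad \omega=w+Zg+sq .
\end{equation}

\begin{lemma}\label{ldyson}
We have $\gamma\asymp1$. There is a constant $r>0$ such that for $|\zeta|,|\sP-\sP_*|\le r$, equation \eqref{dyson} has a unique solution $(q,Z)\in L^\infty\times\mathbb C$ near $(q_*,0)$ with $\av{f(q/q_*-1)}=\zeta$. It is bounded, analytic in $(\zeta,\sP)$, and real for real arguments. At $(0,\sP_*)$,
\[
\partial_\zeta q=g,\qquad \partial_\zeta Z=0,\qquad \partial_\zeta^2Z=-2\gamma,\qquad \partial_EZ=\av g .
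\]
Each of the kernels
\[
q(x)q(x')\big(p\Gamma_\omega(x,x')^2+\nu(x,x')+t\big),\qquad |q(x)q(x')|\big(p|\Gamma_\omega(x,x')|^2+\nu(x,x')+t\big)
\]
has an eigenfunction $b=f+O(|\zeta|+|\sP-\sP_*|)$ in $L^\infty$ with $\av{b^2}=1$. For the first kernel, $b$ is analytic and is real for real arguments.
\end{lemma}

The proof is in Appendix A. We decrease $r$ whenever necessary. From now on $\sP$ is real, $t\ge0$ and $s=k/p\le1$. We denote by $\zeta_c$ the critical point of $Z$, and by $z_c=z_c(\sP)$ its critical value.

Let $W_t$ be an independent GOE matrix with entry variances $(1+\delta_{ij})t/p$. Let $\mathcal W$ be a small fixed neighbourhood of the segment $[0,q_*]$ in complex $L^\infty$. For a \emph{medium} $w\in\mathcal W$ we define the $k\times k$ matrix
\begin{equation}\label{Hw}
(H^w_{k,t})_{ij}=(H+W_t)_{ij}+p\av{T_{\bx_i}(1-wS)^{-1}wT_{\bx_j}}+\delta_{ij}\av{(\nu(\bx_i,\cdot)+t)w}.
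\end{equation}

It is convenient to replace $\mu$ by a large finite sample. Extend $H+W_t$ to an array $\widehat H$ indexed by $\Omega=\{1,\dots,L\}$, where $L$ is a large fixed power of $p$. Give each point of $\Omega$ mass $1/L$. Averages $\av\cdot$, products of kernels, traces and norms on subsets of $\Omega$ refer to this measure, and functions of the latent variable are regarded as functions on $\Omega$. We write $\|\cdot\|$ for the $L^2$ norm or the operator norm, and $\|\cdot\|_2$, $\|\cdot\|_4$ for Schatten norms. A quantity is \emph{negligible} if it is $O(p^CL^{-1/20})$ with $C$ independent of $L$. We choose $L$ so that these quantities are $O(p^{-100})$, and omit them from formulas. In particular, when a kernel has bounded entries, its diagonal and any $p$ of its rows contribute negligibly to its norms.

Draw $u_1,u_2,\dots$ from $\Omega$ uniformly without replacement. The restriction $H_k$ of $\widehat H$ to $I_k=\{u_1,\dots,u_k\}$ has the law of the $k\times k$ corner of $H+W_t$, and we identify the two. After a negligible perturbation of the diagonal, a given $E$ is almost surely not an eigenvalue of any $H_k$. On $\Omega_k=\Omega\setminus I_k$ define the Schur complement and its version with a medium,
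\[
T_k=\widehat H+\widehat H(\cdot,I_k)(E-H_k)^{-1}\widehat H(I_k,\cdot),\qquad
\Gamma_k(w)=T_k(1-pwT_k)^{-1}.
\]
Sums over $I_k$ are ordinary matrix products.

\begin{lemma}\label{lres}
For $w\in\mathcal W$, with overwhelming probability, $\|p\widehat H\|+\|(1-pw\widehat H)^{-1}\|\lesssim1$, and the entries of $\Gamma_0(w)$ are given by the right side of \eqref{Hw} up to negligible errors. The off-diagonal entries are $O_\prec(p^{-1/2})$.

Let $K_0=q^{1/2}\Gamma_0(\omega)q^{1/2}$, with $q,\omega$ as in Lemma \ref{ldyson}. Let $\Theta_0(x,x')$ be $K_0(x,x')^2$ or $|K_0(x,x')|^2$, let $b$ be the corresponding eigenfunction, and put $\Pi=1-b\otimes b$. With overwhelming probability $\Pi\Theta_0b$ is negligible, $\|\Theta_0\|\lesssim1/p$, and $\|(1-j\Pi\Theta_0\Pi)^{-1}\|\lesssim1$ for $0\le j\le p$.
\end{lemma}

The proof is in Appendix B. The lemma shows that, up to a negligible error,
\begin{equation}\label{Hw2}
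H^w_{k,t}=H_k+p\widehat H(I_k,\cdot)(1-pw\widehat H)^{-1}w\widehat H(\cdot,I_k),
\end{equation}
with operators acting on $\Omega_k$. The next lemma refers to this form.

\begin{lemma}\label{lschur}
\emph{(i)} $\Gamma_k(w)-\Gamma_k(w')=p\Gamma_k(w)(w-w')\Gamma_k(w')$.

\emph{(ii)} $\det(E-H^w_{k,t})\det(1-pw\widehat H|_{\Omega_k})=\det(E-H_k)\det(1-pwT_k)$.

\emph{(iii)} Suppose that $\Gamma=\Gamma_k(w)$ has bounded entries, and let $u=u_{k+1}$. Up to a negligible change of the pivot $E-\Gamma(u,u)$,
\[
\Gamma_{k+1}(w)=\Gamma+\frac{\Gamma(\cdot,u)\otimes\Gamma(\cdot,u)}{E-\Gamma(u,u)},
\]
and passing from $k$ to $k+1$ multiplies the two sides of \emph{(ii)} by the pivot. For $m=1,2$, the inverse of the last $m\times m$ block of $(E-H^w_{k+m,t})^{-1}$ is $(E\delta_{il}-\Gamma(u_i,u_l))_{k<i,l\le k+m}$, up to a negligible error.

\emph{(iv)} For real $w$ and a positive function $\rho$, there are real orthonormal $\phi_a$ and real poles $z_a$ with
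\[
p\rho^{1/2}\Gamma_k(w+z\rho)\rho^{1/2}=\sum_a\frac{\phi_a\otimes\phi_a}{z_a-z}.
\]
While $w+z\rho\in\mathcal W$, the matrix $H_{k,t}^{w+z\rho}$ increases with real $z$, and its eigenvalues cross $E$ exactly at the poles, counted with multiplicity.
\end{lemma}

\begin{proof}
Part (i) is the resolvent identity. Parts (ii) and (iii) follow by eliminating $I_k$ and $\Omega_k$ in either order. Drawing $u$ changes the weight of this one index from $pw(u)/L$ to $1/E$. The representation in (iv) follows from (i) and the spectral theorem. The $z$-derivative of \eqref{Hw2} is the Gram matrix, with weight $p\rho$, of the functions $(1-p\widehat H(w+z\rho))^{-1}\widehat H(\cdot,u_i)$. If it annihilated an eigenvector with eigenvalue $E$, then $E$ would be an eigenvalue of $H_k$. So all crossings are transversal, and (ii) identifies them with the poles.
\end{proof}

We next fix a language for error terms. Let $\E_u$ be the expectation over $u=u_{j+1}$, given the array, its latent variables and $u_1,\dots,u_j$. Let $\Psi_j>0$ be deterministic, with $\Psi_0^{-2}\lesssim p$ and $\Psi_{j+1}^{-2}=\Psi_j^{-2}-1\ge1$. A scalar, vector or operator increment $\Delta_j$ is called $O_*(\vartheta_j)$ if
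\[
\|\Delta_j\|\lesssim\vartheta_j,\qquad \E_u\|\Delta_j\|^2\lesssim\Psi_j^2\vartheta_j^2,\qquad \|\E_u\Delta_j\|\lesssim\Psi_j^2\vartheta_j .
\]
This holds, for example, if $\Delta_j$ is centered and bounded by $\Psi_j\vartheta_j$. It also holds if $\|\Delta_j\|\le\vartheta_j$ and $\E_u\|\Delta_j\|\le\Psi_j^2\vartheta_j$.

\begin{lemma}\label{lmart}
Suppose that $X_{j+1}=X_j+A_jX_j+O_*(\vartheta_j)$ before a stopping time. Here the $A_j$ are linear maps with $\|A_j\|\le m\Psi_j^2+\epsilon_j$, where $m\ge0$ is fixed, $\epsilon_j\ge0$ and $\sum\epsilon_j\lesssim1$. If $\vartheta_j\Psi_j^{-2m}$ is deterministic and nondecreasing and $\|X_0\|\prec\vartheta_0$, then $\|X_j\|\prec\vartheta_j$ up to and including the stopping time. For nonnegative scalars $X_j,A_j$, the equation may be replaced by an inequality.
\end{lemma}

\begin{proof}
Let $\Sigma_j$ be the sum of the first $j$ error terms. Since $\sum\Psi_j^2\lesssim\log p$ and the dimension is polynomial in $p$, the matrix Freedman inequality \cite{Tro} gives $\|\Sigma_j\|\prec\vartheta_j$. The difference $X_j-\Sigma_j$ obeys the same recursion with error $A_j\Sigma_j$. It remains to use $\sum\|A_j\|\lesssim\log p$ and $\prod_{i\le l<j}(1+\|A_l\|)\lesssim(\Psi_j/\Psi_i)^{2m}\le\vartheta_j/\vartheta_i$.
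\end{proof}

The last tool is \cite[Theorem 2.2 and Lemma 2.3]{LY}, stated for the right edge.

\begin{lemma}\label{lLY}
Let $V$ be a deterministic real symmetric $k\times k$ matrix with $\|V\|\le k^C$, and let $G_V(z)=k^{-1}\tr(z-V)^{-1}$. Let $\eta_*=k^{-\phi}$ with $0<\phi\le2/3$. Suppose that $\lmax(V)\le e+\eta_*$ and that, for $0\le\kappa\le c$,
\begin{align*}
|\Im G_V(e+\kappa+\ii\eta)|&\asymp\eta/\sqrt{\kappa+\eta},&&\eta_*\le\eta\le10,\\
|\Im G_V(e-\kappa+\ii\eta)|&\asymp\sqrt{\kappa+\eta},&&\eta_*+\sqrt{\eta_*\kappa}\le\eta\le10 .
\end{align*}
Let $k^c\sqrt{\eta_*}\le t\le k^{-c}$, let $W$ be a GOE matrix with off-diagonal variance $t/k$, and let $e_t$ minimize $E+tG_V(E)$ over $E>\lmax(V)$. Then
\[
k^{2/3}\,\frac{\lmax(V+W)-e_t-tG_V(e_t)}{(t^3G_V''(e_t)/2)^{1/3}}\stackrel d\longrightarrow TW_1 .
\]
\end{lemma}

\section{Main Technical Results}

Fix $\sP=(k/p,t,w,E)$ and $\zeta$, and let $q,Z,b$ be as in Lemma \ref{ldyson}. Unless both kernels are being discussed, $b$ belongs to the first. We let the medium evolve by
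\begin{equation}\label{char}
w_j=w+\big(Z-y_j(\zeta)\big)g+\frac{k-j}{p}\,q,\qquad y_j(\zeta)=\frac1p\sum_{i\le j}\xi(u_i),\qquad \xi=\frac{b-\av b}{\av{bg/q}} .
\end{equation}
It starts at $\omega$ and ends at $w+\widehat Zg$, where $\widehat Z(\zeta)=Z(\zeta)-y_k(\zeta)$. The random term is chosen to cancel the noise in the one unstable direction, and it is the source of the linear statistic in \eqref{maineq}. By Hoeffding's inequality and Cauchy's formula, $y_j(\zeta)$ and its derivatives in $\zeta$ and $E$ are uniformly $O_\prec(p^{-1/2})$. Hence $\widehat Z$ has a real critical point $\hat\zeta=\zeta_c+O_\prec(p^{-1/2})$. Its critical value satisfies
\begin{equation}\label{zhat}
\hat z=z_c-y_k+O_\prec\big(p^{-1}+p^{-1/2}|\sP-\sP_*|\big),
\end{equation}
where $y_k$ without an argument is the statistic of Section 1. We set
\begin{equation}\label{Kd}
K_j=q^{1/2}\Gamma_j(w_j)q^{1/2},\qquad d_j(x)=1-q(x)\big(E-\Gamma_j(w_j)(x,x)\big),
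\end{equation}
and let $\Theta_j(x,x')$ be $K_j(x,x')^2$ or $|K_j(x,x')|^2$. For $\beta=\Im\zeta>0$ the control parameters are
\[
\varrho_j=\frac{k-j}{p}+\frac{\Im Z}{2\beta},\qquad \Psi_j=(p\varrho_j)^{-1/2},\qquad \theta_j=\Psi_j/\beta .
\]

\begin{theorem}[Local law]\label{local}
Fix $\delta>0$. Suppose that $\Im Z\ge p^{-2/5}\beta$, $j\le k$ and $\theta_j\le p^{-\delta}$. Then, for both choices of $\Theta$,
\[
\max_x|d_j(x)|+\max_{x\ne x'}|K_j(x,x')|\prec\Psi_j,\qquad \|\Theta_j\Pi\|\prec\Psi_j^2(\varrho_j+\theta_j).
\]
If $\chi\in[\beta,1]$ is deterministic and $\|K_i\|_4^2\prec\chi\Psi_i^2\theta_i$ for all $i\le j$, then
\begin{equation}\label{avlaw}
\av{bd_j}\prec\chi\Psi_j\theta_j .
\end{equation}
The value $\chi=1$ is always allowed.
\end{theorem}

\begin{theorem}[Rigidity]\label{rigid}
There is a constant $r'>0$ such that the following bounds hold for $|\sP-\sP_*|\le r'$, simultaneously for real $|z|\le r'$.

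\emph{(a)} Fix $\delta>0$ and let $z\le\hat z-p^{-2/3+\delta}$. Then $\lmax(H_{k,t}^{w+zg})<E$ with overwhelming probability. If $\zeta<\hat\zeta$ solves $\widehat Z(\zeta)=z$, then $\max|d_k|\prec p^{-1/2}(\hat z-z)^{-1/4}$.

\emph{(b)} Let $1-s+t+\|w\|_\infty+|z|\le p^{-1/4}$, and let $\widehat E$ be the value of $E$ for which $\hat z=z$. Then $\lmax(H_{k,t}^{w+zg})-\widehat E\prec p^{-2/3}$, and the number of eigenvalues of $H_{k,t}^{w+zg}$ above $E$ is
\[
p\,\mathfrak a(E)(\widehat E-E)_+^{3/2}+O_\prec\big(1+p^{3/5}|\widehat E-E|\big).
\]
Here $\mathfrak a(\widehat E)=\frac{2}{3\pi}\varsigma^{-3/2}+O(p^{-1/4})$ and $\mathfrak a'=O(1)$, with overwhelming probability.
\end{theorem}

The third result says that, as far as four moments can tell, the eigenfunctions $\phi_a$ near the edge look like $\sqrt f$ times independent Gaussian variables. It plays the role of the fourth cumulant estimate in \cite{CL}.

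\begin{theorem}[Moment rule]\label{wick}
There are $c,C>0$ such that the following holds for all small $\epsilon>0$. Let $|\sP-\sP_*|\le p^{-1/4}$ and $q=q(\zeta_c)$. For $|z-\hat z|\le p^{-2/3+\epsilon}$ and $|\Im z|\ge p^{-2/3-\epsilon}$, define $K,d$ as in \eqref{Kd} from $\Gamma_k(w+zg)$. Let $K',d'$ belong to a second such point $z'$. Put $\bar d=\av{fd}$, $\bar d'=\av{fd'}$ and $\cT=\tr fKfK'$. Let $\phi,\phi'$ be bounded deterministic functions. With overwhelming probability, for all $z,z'$,
\begin{gather}
\max_x|d(x)|+\max_{x\ne x'}|K(x,x')|\le\psi:=p^{-1/3+C\epsilon},\label{psi}\\
\av{\phi d}=\av{\phi f}\bar d+O(p^{-1/3-c}),\qquad
\tr\phi K\phi'K'=\av{\phi f}\av{\phi'f}\cT+O(p^{-2/3-c}),\label{que}\\
\av{dd'}=\bar d\bar d'+2\cT+O(p^{-2/3-c}).\label{four}
\end{gather}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{local}]
We drop the time index and mark the next time by $+$. Let $\lambda=p^\epsilon$ with $\epsilon$ arbitrarily small. Put $\Lambda=\lambda\Psi$ and $\theta'=\lambda^C\theta$, where the absolute constant $C$ may grow from line to line. We often use $\Psi=\beta\theta\le\chi\theta$. For each choice of $\Theta$ write
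\[
\Theta=\tau\,b\otimes b+b\otimes e+e\otimes b+B,\qquad e=\Pi\Theta b,\qquad B=\Pi\Theta\Pi,
\]
and let $B_j^\circ=B_0(1-jB_0)^{-1}$. By Lemma \ref{lres}, $\|B^\circ\|\lesssim1/p$. We stop as soon as one of the bounds
\begin{gather*}
|d(x)|,\ |K(x,x')|\le\Lambda\quad(x\ne x'),\qquad \|e\|+\|B-B^\circ\|\le\Psi^2\theta^{1/2},\\
|\Im y_j(\zeta)|\le p^{-0.45}\beta,\qquad \|K\|_4^2\le\lambda\chi\Psi^2\theta
\end{gather*}
fails. It suffices to improve those in the first line. Estimates that have been proved with overwhelming probability are added to the stopping rule as we go. An entry is followed only until one of its indices is drawn.

\emph{Step 1. One elimination.}
Since $\Im q=(g+O(r))\beta$, we have $\Im w_j\ge\varrho\Im q$ and $\Im w_j\asymp\varrho\beta$. Lemma \ref{lschur}(i) with $w'=\bar w$ gives the Ward identity
\begin{equation}\label{ward}
p\Big\langle|K(x,\cdot)|^2\,\frac{\Im w_j}{|q|}\Big\rangle=\frac{\Im q(x)}{|q(x)|}+O(\Lambda),
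\end{equation}
and also $\|\Gamma_j(w_j)\|\le1/(p\min\Im w_j)$. Using the Schur test with the function $\Im q/|q|$, we get
\begin{equation}\label{apriori}
\|K(x,\cdot)\|\lesssim\Psi,\qquad \|K\|\lesssim\Psi\theta,\qquad \|\Theta\|\le\Psi^2(1+\theta').
\end{equation}
In particular $\|K\|_4^2\lesssim\Psi^2\theta$, so $\chi=1$ is allowed. Also $|\tau|\le\|\Theta\|+C\|e\|$.

Let $v=K(\cdot,u)$, $\alpha=1/(1-d(u))$ and $D=1+\xi(u)g/q$. By Lemma \ref{lschur} and \eqref{char},
\begin{equation}\label{step}
K_+=(1+\widetilde KD)^{-1}\widetilde K,\qquad \widetilde K=K+\alpha\,v\otimes v .
\end{equation}
Therefore
\begin{gather}
K_+-K=\alpha\,v\otimes v-KDK+R,\label{inc}\\
R=-\alpha\,(KDv)\otimes v-\alpha\,v\otimes(KDv)-\alpha^2\av{Dv^2}\,v\otimes v+\widetilde KDK_+D\widetilde K .\nonumber
\end{gather}
We have $\E_uD=1$ and $\E_u\,v\otimes v=K^2$, so $v\otimes v-KDK$ is centered. The function $D$ is a combination of $1$ and $g/q$ with bounded coefficients. Hence \eqref{apriori} shows that $(KDv)(x)$ is $O(\Psi^2)$, and $O(\Psi^2\theta)$ in $L^2(u)$. It follows that
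\begin{equation}\label{Rb}
|R(x,x')|\lesssim\Lambda^3,\qquad \|R(x,x')\|_{L^2(u)}\lesssim\Psi^3\theta',\qquad
\E_u\|R\|_2+\E_u|\tr bR|\lesssim\chi\Psi^3\theta' .
\end{equation}
For the last bound we used $\|K\phi K\|_2\lesssim\|K\|_4^2$ for bounded $\phi$.

\emph{Step 2. The Riccati equation.} We claim that, in operator norm,
\begin{equation}\label{ric}
\Theta_+=\Theta+\Theta^2+O_*(\Psi^2\theta').
\end{equation}
Write $\Theta=K\circ K^\sharp$, where $\circ$ is the entrywise product and $\sharp$ is the identity or complex conjugation. The kernel $(v\otimes v)\circ K^\sharp$ is $K^\sharp$ multiplied on both sides by $v$, so its operator norm is $O(\Lambda^2\Psi\theta)$. The kernel $(KDK)\circ K^\sharp$ is a weighted average of such kernels and obeys the same bound. Their difference is centered, and is thus an admissible error. So are the terms containing $\alpha-1=O(\Lambda)$ or $R$, by \eqref{Rb}. The part of $\Theta_+-\Theta$ that is quadratic in \eqref{inc} equals $(vv^\sharp)\otimes(vv^\sharp)$, up to a kernel with Hilbert-Schmidt norm $O(\Lambda^5+\Lambda^2\|K\|_4^2)$. This main term has mean $\Theta^2$ and norm $O(\Lambda^4)$. This proves \eqref{ric}.

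When the error in \eqref{ric} is applied to the bounded function $b$, it is even $O_*(\chi\Psi^2\theta')$. Only the centered linear term needs a new estimate. It becomes
\[
v(x)(K^\sharp bK)(x,u)-(KDKbK^\sharp)(x,x),
\]
whose norm in $L^2(x,u)$ is $O(\Lambda\|K\|_4^2)$. Projecting \eqref{ric}, we obtain
\[
e_+=e+(\tau+B)e+O_*(\chi\Psi^2\theta'),\qquad B_+=B+B^2+e\otimes e+O_*(\Psi^2\theta').
\]
The stopping rule gives $\sum_j(\|B_j\|+\|e_j\|)\lesssim1$ and $\|e\otimes e\|\le\Psi^4\theta$. Moreover $B^\circ_+=B^\circ+(B^\circ)^2+O(p^{-3})$. Apply Lemma \ref{lmart} to $e$ with $m=1$, and to $X=B-B^\circ$ with $m=0$ and $AX=BX+XB^\circ$. The result is
\begin{equation}\label{eB}
\|e\|\prec\chi\Psi^2\theta',\qquad \|B-B^\circ\|\prec\Psi^2\theta' .
\end{equation}
This improves the second stopping bound. Since $1/p=\Psi^2\varrho$, it also gives the bound on $\Theta\Pi$.

\emph{Step 3. Fourth moments.} Fix $x$. Let $P=|K(x,\cdot)|^2$, $Q=\av{P^2}$ and $\phi=P\,\overline{K(x,\cdot)}$. The part of $Q_+-Q$ that is linear in \eqref{inc} is four times the real part of
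\[
\alpha v(x)(K\phi)(u)-(KDK\phi)(x)+(R\phi)(x).
\]
As $\|K\phi\|\lesssim\Psi^4\theta'$, this is $O_*(\Psi^4\theta')$. The rest is at most $CP(u)(\Theta P)(u)+O(\Psi^6\theta')$, with $\Theta=K\circ\bar K$. We have $P(u)(\Theta P)(u)\lesssim\Lambda^6$, and its mean is
\[
\av{P\,\Theta P}\lesssim\Psi^2\av P^2+(\|B\|+\|e\|)Q\lesssim\Psi^6+(\|B\|+\|e\|)Q .
\]
Lemma \ref{lmart} with $m=0$ gives $Q\prec\Psi^4$. The point is that no factor $\lambda$ appears.

\emph{Step 4. The diagonal.} Now let $\Theta=K\circ K$. By \eqref{inc},
\[
d_+=d+\big(\Theta(\cdot,u)-\Theta D\big)+d(u)\Theta(\cdot,u)+\diag R+O(\Lambda^4).
\]
The bracket is centered, and its norm is $O_\prec(\Psi^2)$ by Step 3. The next term has mean $\Theta d$, and $\Pi\Theta d=B\Pi d+\av{bd}e$. So Lemma \ref{lmart} with $m=0$ gives $\|\Pi d\|\prec\Psi$.

For the remaining component we use $\av{bD}=b(u)$, which holds by the choice of $\xi$. Thus
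\[
\av{bd_+}=\av{bd}+\big(e(u)-\av{eD}\big)+\tau b(u)d(u)+e(u)d(u)+\tr bR+O(\Lambda^4).
\]
The bracket is centered, and $|e(u)|\lesssim\Psi^2$. By \eqref{Rb} and \eqref{eB}, the right side equals $(1+\tau)\av{bd}+O_*(\chi\Psi\theta')$. Lemma \ref{lmart} with $m=1$ gives $\av{bd}\prec\chi\Psi\theta'$. In particular $\|d\|\prec\Psi$.

\emph{Step 5. The entries.} Fix $x,x'$, possibly equal. The centered term $v(x)v(x')-(KDK)(x,x')$ is $O(\Lambda^2)$, and its variance is $O_\prec(\Psi^4)$ by Step 3. Steps 3 and 4 give $\E_u|(\alpha-1)v(x)v(x')|\prec\Psi^3$. Together with \eqref{Rb} and Lemma \ref{lmart}, this yields $K_j(x,x')-K_0(x,x')\prec\Psi_j$, again without a factor $\lambda$. By Lemma \ref{lres}, the first stopping bound is improved. So with overwhelming probability we never stop, and the theorem follows because $\epsilon$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
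(a) By monotonicity in $z$, a net argument and a change of $\delta$, it suffices to treat $z=\widehat Z(\zeta_0)$ for a deterministic real $\zeta_0\le\zeta_c-p^{-1/3+\delta}$. A superscript $0$ denotes evaluation at $\zeta_0$. Let $\rho_i=\partial_\zeta w_i(\zeta_0)$, so that $\rho_i\asymp(k-i)/p+\zeta_c-\zeta_0$.

Fix $j\le k$ and $0<\epsilon<\delta/2$. Choose $\beta$ so that $\theta_j\asymp p^{-\epsilon/2}$ at $\zeta=\zeta_0+\ii\beta$. Then $\rho_i\asymp\varrho_i$, $\beta\ge p^{-1/2}$, and
\[
p\beta^3\asymp p^{\epsilon}\beta/\varrho_j\lesssim p^{-3(\delta-\epsilon)/2}.
\]
For $i\le j$, let $z_a$ be the poles of $\Gamma_i(w_i^0+z\rho_i)$, and put
\[
\mathcal D_i=\sum_a\frac{\beta^4}{(z_a^2+\beta^2)^2},\qquad J(\beta)=\tr b^0q^0\Gamma_i(w_i^0+\ii\beta\rho_i).
\]
Since $b^0q^0\asymp1$, Lemma \ref{lschur}(iv) shows that $\mathcal D_i\asymp p\varrho_i\beta\,\Im\big(J(\beta)-\tfrac12J(2\beta)\big)$.

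We have $w_i(\zeta)=w_i^0+\ii\beta\rho_i+O(\beta^2)$. By Lemma \ref{lschur}(i), this error multiplies $\Gamma_i$ by an operator $1+O(\beta/\varrho_i)$ and changes $J$ by $O(p\beta^2\Psi_i^2)$. Also $b^0q^0/q=b+O(\beta)$. Theorem \ref{local} therefore gives
\[
J(\beta)=\av{b^0q^0(E-1/q(\zeta))}+O_\prec\big(\chi\Psi_i\theta_i+\beta\Psi_i+p\beta^2\Psi_i^2\big),
\]
and likewise for $2\beta$. The main term is analytic in $\zeta$ and real on the real axis, so it contributes $O(\beta^3)$ to $\Im(J(\beta)-\frac12J(2\beta))$. We conclude that
\[
\mathcal D_i\prec\chi+p\beta^3 .
\]
On the other hand, $\|K_i\|_4^2\lesssim\mathcal D_i^{1/2}\Psi_i^2\theta_i^2$ at both $\beta$ and $2\beta$. Taking $\chi=1$ gives $\mathcal D_i\prec1$. Hence $\chi=\theta_j+\beta$ is allowed, and then $\mathcal D_j=o(1)$ with overwhelming probability. So at time $j$ there is no pole in $[-\beta,\beta]$.

It follows that $\Gamma_j(w_j^0)$ satisfies the first two bounds of \eqref{apriori}. By Lemma \ref{lschur}(i), its entries differ from those of $\Gamma_j(w_j(\zeta))$ by $O(p\varrho_j\beta\Psi_j^2)=O(p^{\epsilon/2}\Psi_j)$. For $j=k$ this gives the bound on $d_k$. For every $j$ it shows that the pivot $E-\Gamma_j(w_j^0)(u,u)$ is positive.

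We now obtain $H_{j,t}^{w_j^0}<E$ by induction on $j$. Removing the negligible weight of $u$ from the medium cannot make the determinant in Lemma \ref{lschur}(ii) vanish. Adding a row with positive pivot preserves positive definiteness. The subsequent change of the medium by $O(1/p)$ cannot make the determinant vanish either, because $\|\Gamma_{j+1}(w_j^0)\|=o(1)$.

(b) Let $z_a$ now be the poles of $\Gamma_k(w+zg)$, and let $m(z)=\sum_a(z_a-z)^{-1}=p\tr g\Gamma_k(w+zg)$. Solve $\widehat Z(\zeta)=z$ for $\Im z>0$. Then $\zeta-\hat\zeta$ is an analytic function of $E$ and $\sqrt{\hat z-z}$, with leading term close to $-\sqrt{(\hat z-z)/\gamma}$, and $\beta\asymp|\Im\sqrt{\hat z-z}|$. Theorem \ref{local} applies when
\begin{equation}\label{dom}
\Im z\ge2p^{-2/5}\beta,\qquad p\beta\Im z\ge p^\delta ,
\end{equation}
and there $\varrho_k\asymp\Im z/\beta$. It holds simultaneously on this set, since all Lipschitz constants in $\zeta$ are polynomial in $p$. As $g/q=b+O(|\zeta|+|\sP-\sP_*|)$, we get
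\begin{equation}\label{mz}
m(z)=p\av{g(E-1/q)}+O_\prec\big((\Im z)^{-1}+p(|\zeta|+|\sP-\sP_*|)\Psi_k\big).
\end{equation}

Take a real $z\ge\hat z$ and put $\kappa=z-\hat z+p^{-2/3+\delta}$. By (a), the number of eigenvalues above $E$ is the number of poles between $\hat z-\kappa$ and $z$. Integrate $m$ around the rectangle over this interval with half-height $\kappa$. Where \eqref{dom} holds, the error in \eqref{mz} contributes
\[
O_\prec\big(1+p^{1/2}\kappa^{3/4}(\kappa^{1/2}+p^{-1/4})\big)=O_\prec(1+p^{3/5}\kappa).
\]
On each vertical side, let $\eta_0$ be the least height above which \eqref{dom} holds. Checking one pole at a time gives
\[
\int_0^{\eta_0}\Re\big(m(x+\ii\eta)-m(x+\ii\eta_0)\big)d\eta\lesssim\eta_0\Im m(x+\ii\eta_0)\prec p^\delta+p^{3/5}\kappa .
\]
The main term of \eqref{mz} obeys the same bound. Its contour integral is $p(z-\hat z)^{3/2}$ times an analytic function of $(z,E)$. Since $\partial_\zeta\av{g(E-1/q)}=\av{f^2}=1$ at $(0,\sP_*)$, this function equals $2/(3\pi\sqrt\gamma)+O(p^{-1/4}+|E-E_+|)$. Now use $\partial_E\hat z=\av g+O(p^{-1/4}+|E-E_+|)$ and let $\delta$ be small. This proves the counting formula for $z\ge\hat z$. The case $z<\hat z$ follows by monotonicity. The bound on $\lmax$ follows from the counting formula and (a), applied on a net of values of $E$.
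\end{proof}

For Theorem \ref{wick} we first work slightly above the microscopic scale. For $m=2$ and $m=4$ consider the $m$-linear forms
\begin{gather*}
\kappa_2(v_1,v_2)=\av{\phi v_1v_2},\qquad\text{with $\phi$ bounded and }\av{\phi f}=0,\\
\kappa_4(v_1,\dots,v_4)=\av{v_1v_2v_3v_4}-\av{fv_1v_2}\av{fv_3v_4}-\av{fv_1v_3}\av{fv_2v_4}-\av{fv_1v_4}\av{fv_2v_3}.
\end{gather*}
Let $Y_j(x_1,\dots,x_m)=\kappa_m(K_j^\sharp(x_1,\cdot),\dots,K_j^\sharp(x_m,\cdot))$. Each argument may or may not be conjugated, and the $x_i$ may coincide.

\begin{lemma}\label{lY}
Let $|\sP-\sP_*|\le p^{-1/4}$, $\delta=1/200$ and $\zeta=\zeta_c+(\ii-1)p^{-1/3+\delta}$. Then $\max|Y_k|\le p^{-1/10}\Psi_k^m$ with overwhelming probability.
\end{lemma}

\begin{proof}
Here $\Psi_k\asymp p^{-1/3-\delta/2}$, $\theta_k\asymp p^{-3\delta/2}$ and $b=f+O(p^{-1/4})$. We keep the notation and the conclusions of the proof of Theorem \ref{local}.

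A \emph{pattern} is a family of disjoint blocks of size one or two in $\{1,\dots,m\}$. Given a pattern, we identify the variables within each block and freeze the variables outside the blocks. We then take the $L^2$ norm of $Y$ in the block variables, with weight $f$ for singletons and no weight for pairs. Let $M_l$ be the largest such norm over all patterns with at least $l$ blocks, all frozen values and all conjugations. Thus $M_0\asymp\max|Y|$ and $M_5=0$.

By \eqref{step}, one elimination applies to each variable of $Y$ the operator $(1+\widetilde KD)^{-1}(1+A)$ or its conjugate, where $A\phi=\alpha\phi(u)v$. This operator equals $1+\Delta+\widetilde R$, with
\[
\Delta=A-KD,\qquad \widetilde R=-KDA-AKD-AKDA+(\widetilde KD)^2(1+\widetilde KD)^{-1}(1+A).
\]
If $|\phi|\le1$ and $\phi$ does not depend on $u$, then \eqref{apriori} gives $|\Delta\phi|\lesssim\Lambda$, $|\widetilde R\phi|\lesssim\Lambda^2$ and $\|\widetilde R\phi(x)\|_{L^2(u)}\lesssim\Psi^2\theta'$. With a subscript indicating the variable acted on, it follows that
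\begin{equation}\label{Yinc}
Y_+=Y+\sum_i\Delta_iY+\sum_{i<i'}\Delta_i\Delta_{i'}Y+O_*(\theta'M_0).
\end{equation}
Fix a pattern with $l$ blocks, write $\|\cdot\|$ for its norm, and put $\vartheta=\lambda^CM_{l+1}+\theta'M_0$. We record two facts.

(1) If $i$ is not a singleton block, making it one increases the number of blocks. So $\|\Delta_iY\|$ is $O(\Lambda M_{l+1})$ in $L^2(u)$. Since $\Delta_iY$ is centered apart from the factor $\alpha$, it is $O_*(\vartheta)$.

(2) We have $\Delta_i\Delta_{i'}Y=O_*(\vartheta)$, apart from an additional term of norm at most $\Psi^2\|Y\|$ when $\{i,i'\}$ is a block. As $|\Delta_i\Delta_{i'}Y|\lesssim\Lambda^2M_0$, only the mean needs to be estimated. If $i$ or $i'$ is a singleton, then after averaging over $u$ the operator $K$ acts in that variable on functions of size $O(\Lambda M_0)$, and we use $\|K\|\lesssim\Psi\theta$. Otherwise expand the product. The mean of each term is bounded by $C\Lambda^2$ times a norm of $Y$ in which $i,i'$ are detached from their blocks, as one pair for $A_iA_{i'}$ and as two singletons for the other terms. The new pattern has more blocks, except for $A_iA_{i'}$ when $\{i,i'\}$ was a block. In that case the mean is $\Theta$ or $\bar\Theta$ applied in the block variable, up to $O(\Lambda^3M_0)$, and \eqref{apriori} applies.

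\emph{Early times.} For the empty pattern, these facts give $Y_+=Y+O_*(\lambda^CM_1+\theta'M_0)$. We have $M_0\lesssim\Lambda^m$, and we claim that
\[
M_1\lesssim\lambda^C\Psi^m(\theta+\varrho+p^{-1/4}).
\]
It suffices to consider one block. In a singleton variable, $Y$ is $K^\sharp$ applied to a function of size $O(\Lambda^{m-1})$, which gains the factor $\theta$. In a pair variable and up to conjugation, $Y=\Theta\phi$ for $m=2$, while for $m=4$ it is $\Theta(v_3v_4-\av{fv_3v_4}f)$ minus two terms of the form $(K^\sharp fv_3)(K^\sharp fv_4)$. The claim follows from the bounds on $\|\Theta\Pi\|$ and $\|K\|$. Its right side is nondecreasing in time, so by Lemma \ref{lmart} it also bounds $M_0$. At a time $j_1$ with $\varrho\asymp p^{-1/9}$ we have $\theta\le p^{-1/9}$. Therefore $M_0\le\lambda^Cp^{-1/9}\Psi^m$ at time $j_1$.

\emph{Late times.} From $j_1$ on, we stop when $M_l>\mathcal M_l:=\lambda^{-c_l}p^{-1/10}\Psi^m$ for some $l$. The constants $0=c_0<c_1<\dots<c_5$ are chosen below.

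Let $i$ be a singleton, say without conjugation. The function $\Im w_j/|q|$ is a multiple of $f$ of order $\varrho\beta$, and $q$ is real, both up to a relative error $O(p^{-1/4})$. So the identity $\Gamma-\bar\Gamma=2\ii p\,\bar\Gamma(\Im w_j)\Gamma$ expresses $(\bar Kf)_iY$ through the two versions of $Y$ with and without conjugation in the $i$-th argument. As $1/(p\varrho\beta)=\Psi\theta$, this gives the pointwise bound
\[
|(\bar Kf)_iY|\lesssim\Psi\theta\,(M_0+p^{-1/4}\Lambda^m)+\Psi p^{-1/4}M_0\lesssim p^{-\delta}\Psi\mathcal M_0 .
\]
This function appears when we integrate over $x_i$ in the inner product of $A_iY$ with $Y$, or with $\Delta_{i'}Y$ for $i'\ne i$. Also $\|(KD)_iY\|\lesssim\Psi\theta M_0$. Hence the inner products of $\Delta_iY$ with $Y$ and with $\Delta_{i'}Y$ are $O_*(\lambda^Cp^{-\delta}\mathcal M_0^2)$, the first because it is centered apart from $\alpha$. Finally, \eqref{ward} gives $\av{f|v|^2}\le\Psi^2f(u)(1+p^{-\delta})$. Thus
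\[
\|\Delta_iY\|^2\le\Psi^2\|Y\|^2+O_*(\lambda^Cp^{-\delta}\mathcal M_0^2).
\]

Now take the squared norm of \eqref{Yinc}. Each singleton contributes $\Psi^2\|Y\|^2$ and each pair contributes $2\Psi^2\|Y\|^2$, so
\[
\|Y_+\|^2\le(1+m\Psi^2)\|Y\|^2+O_*\big(\lambda^C\mathcal M_0(\mathcal M_{l+1}+p^{-\delta}\mathcal M_0)\big).
\]
Take $c_{l+1}=2c_l+C+1$, and then take the exponent of $\lambda$ small. Lemma \ref{lmart}, started at $j_1$, gives $\|Y\|^2\prec\lambda^{-1}\mathcal M_l^2$. So with overwhelming probability we never stop.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wick}]
Apply Theorem \ref{local} at $\zeta=\zeta_c+(\ii-1)p^{-1/3+\epsilon}$, and move from $\widehat Z(\zeta)$ to $z$ by Lemma \ref{lschur}(i). The distance is $O(p^{-2/3+2\epsilon})$, so the norms of the rows grow by a factor $O(p^{3\epsilon})$. A second use of the same identity gives \eqref{psi}.

Next take $\zeta$ as in Lemma \ref{lY}. Let $K^\circ,d^\circ$ be defined like $K,d$, at the point $z^\circ=\widehat Z(\zeta)$. Theorem \ref{local} gives
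\begin{equation}\label{ref}
\|K^\circ\|_2+\|d^\circ-(\zeta-\zeta_c)f\|\prec p^{-1/3-\delta/2}.
\end{equation}
Lemma \ref{lY} applies to $K^\circ$, since $q(\zeta)/q(\zeta_c)=1+O(p^{-1/4})$. With $\rho=p(z-z^\circ)g/q$ we have
\[
A:=K-K^\circ=K^\circ(\rho+\rho K\rho)K^\circ .
\]
So $A$ is an integral of the kernels $K^\circ(x,\cdot)\otimes K^\circ(x',\cdot)$ against a complex measure in $(x,x')$. By \eqref{psi}, its total variation is $O(p^{1/3+5\delta})$. The same holds for $A'=K'-K^\circ$. Integrating the bound of Lemma \ref{lY}, we obtain for $\av{\phi f}=0$
\begin{gather*}
\tr\phi A\lesssim p^{-1/3-1/20},\qquad \tr\phi A\phi'A'\lesssim p^{-2/3-1/20},\\
\av{\diag A\,\diag A'}-\tr fA\,\tr fA'-2\tr fAfA'\lesssim p^{-2/3-1/20}.
\end{gather*}
By \eqref{ref}, $A$ is within $O_\prec(p^{-1/3-\delta/2})$ of $K$ in Hilbert-Schmidt norm. The components of $\diag A$ and $d$ orthogonal to $f$ are equally close. This proves \eqref{que} and \eqref{four} with $c=\delta/4$.
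\end{proof}

\section{Green function comparison theorem}

In this section the last rows of $H$ are exchanged, one at a time, for a GOE component. Fix a small $\epsilon>0$, and let $k_0=p-\lfloor p^{2/3+\epsilon}\rfloor$ and $\Delta t=1/(p\av g^2)$. We define deterministic parameters $\sP_k=(k/p,t_k,w^{(k)},E_k)$ for $k_0\le k\le p$, starting from $\sP_p=\sP_*$. If $q,\omega$ solve \eqref{dyson} for $\sP_k$ at $\zeta_c$, put
\[
w^{(k-1)}=w^{(k)}+q/p,\qquad t_{k-1}=t_k+\Delta t,\qquad E_{k-1}=E_k+\av\omega\Delta t .
\]
The same pair $(q,Z)$ solves \eqref{dyson} for $\sP_{k-1}$, and $\partial_\zeta Z=O(1/p)$ there. So $z_c$ changes by $O(p^{-2})$ in each step. By \eqref{zhat},
\begin{equation}\label{Pk}
|\sP_k-\sP_*|\lesssim p^{-1/3+\epsilon},\qquad z_c(\sP_k)\lesssim p^{-1},\qquad \hat z=-y_k+O_\prec(p^{-3/4}).
\end{equation}

Let $\mathcal H_k(z)$ be the matrix \eqref{Hw} of size $k$ with $t=t_k$ and medium $w^{(k)}+(z-y_k)g$. Let $\eta=p^{-2/3-3\epsilon}$, $z_1=-p^{-2/3+\epsilon}+\ii\eta$ and $z_2=x_0+\ii\eta$, where $x_0=O(p^{-2/3})$ is real. Define
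\[
\ell(z)=\log\det(E_k-\mathcal H_k(z)),\qquad X_k=\frac1\pi\Im\big(\ell(z_1)-\ell(z_2)\big),
\]
with a branch that is continuous on $[z_1,z_2]$. Finally, let $\tilde y_k=\sqrt p\,y_k/\sigma$, where $\sigma^2=\max(\Var f(\bx_1),p^{-1/2})$.

\begin{theorem}\label{gfc}
Let $\Phi:\mathbb R^2\to\mathbb R$ be bounded, with three bounded derivatives. If $\epsilon$ is small enough, then
\[
\E\Phi(X_p,\tilde y_p)-\E\Phi(X_{k_0},\tilde y_{k_0})\to0 .
\]
\end{theorem}

\begin{proof}
It suffices to show that the expectations for $k$ and $k-1$ differ by $O(p^{-2/3-c})$, with $c$ independent of $\epsilon$. We compare both with an intermediate model. It has size $k-1$, GOE time $t_k$, energy $E_k$ and medium $w^{(k-1)}+(z-y_{k-1})g$. Let $q$ be as in the definition of $\sP_{k-1}$, and let $K,d,\bar d,\cT$ refer to the intermediate model. Theorem \ref{wick} applies with $3\epsilon$ in place of $\epsilon$, by \eqref{Pk}. It is not affected by changes of order $1/p$ in $q$. We may ignore exceptional events because $\Phi$ is bounded.

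Write $X=\sum_a c_a\ell(z_a)$, the sum running over the four points $z_1,z_2,\bar z_1,\bar z_2$. A bounded analytic function of $z$ near $0$ that is real on the real axis contributes $O(p^{-4/3})$ to this sum. We drop such terms from increments of $\ell$. Define
\[
\mathcal A(\bar d,\cT)=-\frac12\,\partial_1\Phi\sum_ac_a\big(\bar d(z_a)^2+\cT(z_a,z_a)\big)+\partial_1^2\Phi\sum_{a,a'}c_ac_{a'}\cT(z_a,z_{a'}),
\]
with the derivatives of $\Phi$ evaluated in the intermediate model. We show that the passage to either neighbour changes $\E\Phi$ by $\E\mathcal A(\bar d,\cT)+O(p^{-2/3-c})$.

\emph{Adding a row.} To reach model $k$, we draw $u$ and subtract $qD/p$ from the medium, where $D=1+(f(u)-\av f)g/q$. By Lemma \ref{lschur} and \eqref{psi}, with $\widetilde K$ as in \eqref{step}, the increment of $\ell$ is
\begin{multline*}
\log(1-d(u))+\tr\log(1+D\widetilde K)\\
=\big(\av{Dd}-d(u)\big)-\tfrac12d(u)^2+(KDK)(u,u)-\tfrac12\tr(DK)^2+O(\psi^3).
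\end{multline*}
The bracket is centered. Since $\av{Df}=f(u)+O(p^{-1/4})$, by \eqref{que} it equals $\bar df(u)-d(u)+O(p^{-1/3-c})$. By \eqref{four}, its covariance at two points $z,z'$ is $2\cT(z,z')+O(p^{-2/3-c})$. By \eqref{que} and \eqref{four}, up to the same error, the other three terms have total mean
\[
-\tfrac12(\bar d^2+2\cT)+\cT-\tfrac12\cT=-\tfrac12(\bar d^2+\cT).
\]
The increment of $\tilde y$ is centered with variance at most $1/p$, so it contributes $O(p^{-1/2}\psi)$. Taylor's formula gives the claim.

\emph{Adding GOE noise.} To reach model $k-1$, we let $W_t$ run as a matrix Brownian motion for time $\Delta t$, while $E$ increases at rate $\av\omega$. Let $G=(E-\mathcal H)^{-1}$, where $\mathcal H$ is the current matrix. Lemma \ref{lschur}(iii) and \eqref{psi} give, for $i\ne l$,
\begin{equation}\label{Gij}
\begin{split}
G_{ii}-q(u_i)&=q(u_i)d^{(il)}(u_i)+O(\psi^2),\\
G_{il}&=\sqrt{q(u_i)q(u_l)}\,K^{(il)}(u_i,u_l)+O(\psi^2).
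\end{split}
\end{equation}
The superscript means that $u_i$ and $u_l$ have not been drawn and are left out of $y_{k-1}$. Put $\mathfrak m=p^{-1}\tr G-s\av q$, where $s=(k-1)/p$. By \eqref{Gij} on a fine net of times, $\mathfrak m\lesssim\psi$ and $\|G\|_2\lesssim p\psi$ on the whole time interval, with overwhelming probability. We stop the process if these bounds fail.

By \eqref{Hw}, the drift of $E-\mathcal H$ is the scalar $s\av q+O_\prec(p^{-1/2})$, and it is a real affine function of $z$. It\^o's formula adds the drift $-((\tr G)^2+\tr G^2)/(2p)$ to $\ell$. Completing the square and dropping a real affine function of $z$, we find
\[
d\ell=-\tr(G\,dW)-\frac p2\Big(\mathfrak m^2+\frac{\tr G^2}{p^2}+O_\prec(p^{-1/2}\psi)\Big)dt .
\]
The covariation of $\ell(z)$ and $\ell(z')$ has rate $2p^{-1}\tr GG'$. Thus $X$ moves by $O_\prec(\psi)$ during the interval. Likewise, It\^o's formula and the bounds $\|G\|_2\lesssim p\psi$, $|\tr G|\lesssim p$ show that $\mathfrak m$ moves by $O_\prec(\psi^2)$, and $p^{-2}\tr GG'$ by $O_\prec(\psi^3)$. So we may freeze the coefficients at the initial time. The change of $\E\Phi$ is
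\[
\av g^{-2}\,\E\mathcal A(\mathfrak m,\,p^{-2}\tr GG')+O(p^{-2/3-c}).
\]

We evaluate this by exchangeability. We have $\mathfrak m=p^{-1}\sum_i(G_{ii}-q(u_i))+O_\prec(p^{-1/2})$. Hence $\mathfrak m^2$ and $p^{-2}\tr GG'$ are, up to admissible errors, averages over pairs $i\ne l$. All pairs give the same expectation, so we may take the two indices drawn last. Leaving them out changes the derivatives of $\Phi$ by $O(p^{-1/4})$ and the entries of $K,d$ by $O(\psi^2)$. We can therefore average \eqref{Gij} over these two draws. This replaces $\mathfrak m^2$ by $\av{qd}^2$ and $p^{-2}\tr GG'$ by $\tr qKqK'$. By \eqref{que}, these equal $\av g^2\bar d^2$ and $\av g^2\cT$ up to $O(p^{-2/3-c})$. This proves the claim and the theorem.
\end{proof}

\section{Proofs of main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathfrak z_k$ be the real value of $z$ at which $\lmax(\mathcal H_k(z))$ reaches $E_k$. By Theorem \ref{rigid} and \eqref{Pk}, $\mathfrak z_k\prec p^{-2/3}$.

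\emph{Step 1. Removing the smoothing.} Let $z_a$ be the poles of $\Gamma_k(w^{(k)}+(z-y_k)g)$. By Lemma \ref{lschur}(ii),
\[
X_k=\frac1\pi\sum_a\int_{-\kappa}^{x_0}\frac{\eta\,dx}{(x-z_a)^2+\eta^2}+o(1),\qquad \kappa=p^{-2/3+\epsilon}.
\]
Put $l=p^{-2/3-\epsilon}$. If $\mathfrak z_k\le x_0-l$, then $X_k\ge1-o(1)$. If $\mathfrak z_k>x_0+l$, then the sum is at most
\[
\frac{C\eta}l\sum_a\frac{\kappa^2}{\kappa^2+z_a^2}\prec\frac\eta l\,p\kappa^{3/2}=p^{-\epsilon/2},
\]
by \eqref{mz}. So a fixed smooth cutoff of $X_k$ lies between the indicators of $\{\mathfrak z_k>x_0+l\}$ and $\{\mathfrak z_k>x_0-l\}$, with overwhelming probability. Let $F_1$ be the distribution function of $TW_1$, and let $\phi\ge0$ be bounded with bounded derivatives. Since $F_1$ is continuous and $\tilde y_p-\tilde y_{k_0}\to0$ in probability, Theorem \ref{gfc} shows that
\begin{equation}\label{goal}
\E\big[\phi(\tilde y_k)\mathbf 1\{-\mathfrak z_k<\gamma^{1/3}p^{-2/3}x\}\big]-F_1(x)\,\E\phi(\tilde y_k)\to0\qquad(x\in\mathbb R)
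\end{equation}
holds for $k=p$ if it holds for $k=k_0$.

\emph{Step 2. The model with a GOE component.} Let $k=k_0$, so that $t=t_k\asymp p^{-1/3+\epsilon}$. Put $x_0=-\gamma^{1/3}p^{-2/3}x$, $w=w^{(k)}+x_0g$ and $V=H_{k,0}^{w-y_kg}$. The event in \eqref{goal} is $\{\lmax(\mathcal H_k(x_0))<E_k\}$, and
\[
\mathcal H_k(x_0)=V+W_t+t\av w+O_\prec(p^{-5/6+\epsilon}).
\]
The matrix $W_t$ is independent of $(V,\tilde y_k)$. Let $\mathcal E(t')$ be the solution $E$ of $z_c(k/p,t',w,E)=0$. Equivalently, it is the least $E$ near $E_+$ for which the solution in Lemma \ref{ldyson} has $Z=0$ at some real $\zeta$. By \eqref{Pk},
\begin{equation}\label{Et}
\mathcal E(t)=E_k-\varsigma p^{-2/3}x+o(p^{-2/3}).
\end{equation}

Theorem \ref{rigid}(b) applies to $V$, with $\widehat E=\mathcal E(0)+O_\prec(p^{-3/4})$ by \eqref{zhat}. It shows that $V$ satisfies the hypotheses of Lemma \ref{lLY} with $\eta_*=p^{-2/3+\epsilon}$, with overwhelming probability. Indeed, consider an interval of length $\eta\ge\eta_*+\sqrt{\eta_*\kappa}$ at distance $\kappa$ below the edge. The main term for its number of eigenvalues is of order $p\eta\sqrt{\kappa+\eta}$, which exceeds the error by a power of $p$.

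It remains to identify the centering and the scale. For GOE time $0$ and $E\ge\mathcal E(0)$, let $\mathfrak g(E)=(k/p)\av q$, where $q$ is the solution with $Z=0$ and $\zeta\le\zeta_c$. Put $\mathfrak g_0=\mathfrak g(\mathcal E(0))$. Lemma \ref{ldyson} gives
\[
\mathfrak g(\mathcal E(0)+\kappa)=\mathfrak g_0-\varsigma^{-3/2}\sqrt\kappa+O(\kappa+p^{-1/4}\sqrt\kappa).
\]
In \eqref{dyson}, the parameter $t$ only shifts $E$ by $t\av\omega$. Therefore
\begin{equation}\label{Et2}
\mathcal E(t)-t\av w=\min_E\big(E+t\mathfrak g(E)\big)=\mathcal E(0)+t\mathfrak g_0-\frac{t^2}{4\varsigma^3}+o(p^{-2/3}).
\end{equation}
Let $\mathfrak G(E)=p^{-1}\tr(E-V)^{-1}$. At $E=\mathcal E(0)+p^{-2/5}$, Theorem \ref{rigid}(a) for $k-1$ rows and Lemma \ref{lschur}(iii) give $(E-V)^{-1}_{ii}=q(\bx_i)+O_\prec(p^{-2/5})$. Hence $\mathfrak G-\mathfrak g\prec p^{-2/5}$ at this point. We compute the increment of $\mathfrak G$ from there by integrating by parts against the counting function in Theorem \ref{rigid}(b). The eigenvalues at a distance of order one contribute $O(p^{-2/5})$ to it. For complex $\kappa$ with $|\kappa|\asymp\Re\kappa\asymp t^2$ we obtain
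\[
\mathfrak G(\mathcal E(0)+\kappa)=\mathfrak g_0-\varsigma^{-3/2}\sqrt\kappa+O_\prec\Big(\frac1{pt^2}+p^{-2/5}\Big).
\]
The error is $O_\prec(tp^{-3\epsilon})$, and Cauchy's formula lets us differentiate. So the convex function $E+t\mathfrak G(E)$ has its minimum at $\kappa=(1+o(1))t^2/(4\varsigma^3)$. The minimum agrees with \eqref{Et2} up to $o(p^{-2/3})$, and $t^3\mathfrak G''/2=(1+o(1))\varsigma^3$ there. Apply Lemma \ref{lLY} conditionally on $(V,\tilde y_k)$, with time $tk/p$. It shows that $p^{2/3}(\lmax(\mathcal H_k(x_0))-\mathcal E(t))/\varsigma$ converges to $TW_1$. By \eqref{Et}, this is \eqref{goal} for $k=k_0$.

\emph{Step 3. Return to $H$.} The Gram matrix $(p\av{T_{\bx_i}T_{\bx_j}})_{i,j\le p}$ has norm $O_\prec(1)$. This follows from the matrix Freedman inequality for $\sum_ipT_{\bx_i}\otimes T_{\bx_i}$, viewed on $\Omega$, since its summands and its mean have bounded norm. Hence \eqref{Hw} gives $H_{p,0}^{zg}=H+zP+O_\prec(z^2)$ for a symmetric matrix $P$. By Theorem \ref{rigid}(b) and \eqref{zhat},
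\[
\lmax(H+zP)=E_++\frac{z+y_p}{\av g}+O_\prec(p^{-2/3}),\qquad |z|\le p^{-1/3}.
\]
The left side is convex in $z$. So its slope is $1/\av g+O_\prec(p^{-1/3})$ on the middle half of this interval. Taking $z=\mathfrak z_p-y_p\prec p^{-1/2}$, we find
\[
-\mathfrak z_p=\av g(\lmax(H)-E_+)-y_p+O_\prec(p^{-5/6}).
\]
Thus \eqref{goal} proves \eqref{maineq}, and shows that its left side is asymptotically independent of $\tilde y_p$. The term $p^{2/3}\gamma^{-1/3}y_p$ of $\Xi_p$ has variance $\alpha_p$. When $\alpha_p$ is bounded below, it is asymptotically normal by Lindeberg's theorem, since $f$ is bounded. This gives (i) and (ii). The last assertion follows by passing to subsequences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
We verify $\mathbf C_1$ and $\mathbf C_2$ with $q_*=x_*$ and $f=1$. Let $R_\pi\phi(x)=\phi(x\pi)$. The operator $S$ commutes with all $R_\pi$, and it annihilates the constants and the sign character. For $n\ge5$, every other irreducible representation of $\mathfrak S_n$ has dimension at least $n-1$. So each nonzero $\sigma_a$ has multiplicity at least $n-1$. As $\sum\sigma_a^2=p$, we get $\|S\|^2\le p/(n-1)$. This also proves the last sentence of the theorem.

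The variable $p\av{T_{\bx_1}T_{\bx_2}}$ has the law of $\vartheta(\pi)=\av{\rho\,R_\pi\rho}$, which has mean zero. For a transposition $\tau$,
\[
\vartheta(\pi)-\vartheta(\tau\pi)=\tfrac12\big\langle(1-R_\tau)\rho\cdot R_\pi(1-R_{\pi^{-1}\tau\pi})\rho\big\rangle=O(1/n).
\]
Maurey's inequality for random permutations \cite{Mau} shows that $\sqrt n\,\vartheta$ has bounded moments. This gives $\mathbf C_1$.

For a constant $x$, invariance shows that $a_x$ is the constant $\varphi(x)-1/x$. Moreover
\[
x^2\varphi'(x)+1=\frac1p\sum_a\Big(\frac{\sigma_ax}{1-\sigma_ax}\Big)^2
\]
is increasing in $x$. It is $O(x^2)$ for small $x$. Since $\sigma_a\ge-1+c$, it reaches $1$ at some $x_*\le1/c$ before the first pole. The multiplicity bound then forces $1-\sigma_ax_*\ge c'$ for all $a$. The right side at $x_*$ is the row sum of $F$, so $F1=1$.

The rows of $F$ are bounded in $L^2$, by invariance and \eqref{major}. Hence its eigenvalues outside the trivial and sign representations are $O(n^{-1/2})$. The eigenvalue of the sign character is $x_*^2\av{\phi^2\operatorname{sgn}}$, where $\phi=(1-x_*S)^{-1}\rho$. We have $\|(1-R_\tau)\phi\|\lesssim n^{-1/2}$, while $R_\tau$ reverses the sign character, so this eigenvalue is $O(n^{-1/2})$ too. Thus $\|F-1\otimes1\|\to0$, and $\mathbf C_2$ holds with $E_+=\varphi(x_*)$. Finally $\av g=x_*$, $\gamma=x_*^3\varphi''(x_*)/2$ and $y_p=0$, so Theorem \ref{main} gives the result.
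\end{proof}

\section{Appendix A}

\begin{proof}[Proof of Lemma \ref{ldyson}]
By $\mathbf C_1$ and $\mathbf C_2$, the operator $(1-wS)^{-1}$ is bounded for $w\in\mathcal W$, and $w\mapsto a_w$ is a bounded analytic map into $L^\infty$. For a small function $\phi$,
\[
a_{w+\phi}(x)=a_w(x)+\big\langle(p\Gamma_w(x,\cdot)^2+\nu(x,\cdot))\phi\big\rangle+p^2(\Gamma_w\phi\Gamma_w\phi\Gamma_w)(x,x)+O(\|\phi\|_\infty^3).
\]
Write $q=q_*(1+\phi)$ and $\Gamma=\Gamma_{q_*}$. For $\sP=(1,0,0,E)$, equation \eqref{dyson} becomes
\[
(1-F)\phi-Zf+q_*(E-E_+)=\phi^2+p^2q_*\diag(\Gamma\phi'\Gamma\phi'\Gamma)+O(\|\phi\|_\infty^3+|Z|^3),
\]
where $\phi'=q_*\phi+Zg$. The linear map $(\phi,Z)\mapsto((1-F)\phi-Zf,\av{f\phi})$ has a bounded inverse on $L^\infty\times\mathbb C$, by $\mathbf C_2$. The analytic implicit function theorem gives the solution, on a neighbourhood of size independent of $p$. At $\sP_*$ we find $\phi=\zeta f+O(\zeta^2)$ and $Z=O(\zeta^2)$. Pairing the equation with $f$ gives the stated derivatives of $Z$.

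To bound $\gamma$, let $A=pq_*^{1/2}\Gamma q_*^{1/2}$. This operator is the function $x/(1-x)$ of $q_*^{1/2}Sq_*^{1/2}$, so $-1+c\le A\le C$. The operator $fAfAf$ is nonnegative. Since $A(x,x')^2\le pF(x,x')$, its trace is at most $p\av{f^2Ff}=p\av{f^3}$. As $\gamma=\av{f^3}+p^{-1}\tr(A\cdot fAfAf)$, we get $c\av{f^3}\le\gamma\le C$.

Finally, the rows of $\sqrt p\,\Gamma_\omega$ are bounded in $L^2$ and Lipschitz in $\omega$. By the Cauchy-Schwarz inequality, both kernels in the lemma are within $O(|\zeta|+|\sP-\sP_*|)$ of $F$ as operators on $L^\infty$. By $\mathbf C_2$, the eigenvalue $1$ of $F$ is simple and uniformly isolated. Perturbation theory gives $b$.
\end{proof}

\section{Appendix B}

\begin{proof}[Proof of Lemma \ref{lres}]
Let $A$ be a bounded real operator and let $m$ be even. Put $M=\E T_{\bx_1}^{\otimes m}$. Then
\begin{equation}\label{major}
\E\av{T_{\bx_1}AT_{\bx_2}}^m=\av{M,A^{\otimes m}M}\le\|A\|^m\|M\|^2=\|A\|^m\,\E\av{T_{\bx_1}T_{\bx_2}}^m .
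\end{equation}
Applying this to real and imaginary parts, we see that the off-diagonal entries of \eqref{Hw} are $O(p^{-1/2})$ in every $L^m$. Below we repeatedly replace an average over one index in $\Omega$ by its conditional expectation. By Rosenthal's inequality the error is negligible with overwhelming probability.

We first compare spectra, in a quantitative form of \cite{KG}. Let $\widehat X$ be an array of the form \eqref{model} on $\Omega$ whose entries have polynomially bounded moments, and let $X$ be its mean kernel. Averaging over the two inner indices shows that $\widehat X^3(i,j)$ equals $\av{X_{\bx_i}\,XX_{\bx_j}}$, up to a kernel of negligible Hilbert-Schmidt norm. This kernel has the same nonzero eigenvalues as $\Sigma^{1/2}X\Sigma^{1/2}$, where $\Sigma=L^{-1}\sum_iX_{\bx_i}\otimes X_{\bx_i}$. Now $\|\Sigma-X^2\|\prec p^CL^{-1/2}$ and $\|\Sigma^{1/2}-|X|\|\le\|\Sigma-X^2\|^{1/2}$. By Weyl's inequality, the ordered eigenvalues of $\widehat X$ and $X$ differ negligibly.

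Applied to $pq_*^{1/2}\widehat Hq_*^{1/2}$, this gives the bounds on $p\widehat H$ and $(1-pw\widehat H)^{-1}$. Let $A$ be the right side of \eqref{Hw}, viewed as a kernel on $\Omega$. Averaging over the middle index gives $A-p\widehat HwA=\widehat H+\mathcal R$, where all entries of $\mathcal R$ are negligible. The terms with $\nu$ and $t$ arise on the diagonal, where the same entry of $\widehat H$ occurs twice. Hence
\[
A-\Gamma_0(w)=\mathcal R+p\widehat Hw(1-p\widehat Hw)^{-1}\mathcal R
\]
has negligible entries too.

It follows that, up to negligible errors, $p\Theta_0$ is an array of the form \eqref{model} whose mean is the corresponding kernel in Lemma \ref{ldyson}. So $\Pi\Theta_0b$ is negligible, and the Schur test gives $\|\Theta_0\|\lesssim1/p$. It also shows that $p\Theta_0$ is within $O(r)$, in operator norm, of the real array obtained at $\zeta=0$, $\sP=\sP_*$, whose mean is $F$.

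On $L^2$ we have $\|F\|=1$, by the Schur test with $f$. The inverse in $\mathbf C_2$ is bounded on $L^2$, by duality and interpolation. So $F\le1-c$ on the orthogonal complement of $f$. By the comparison of spectra, $j\Pi\Theta_0\Pi$ is within $O(r)$ of a self-adjoint operator that is at most $1-c$, for every $0\le j\le p$. For small $r$ this proves the last bound.
\end{proof}

\end{document}
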